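# The phase diagram of two-dimensional Kac ferromagnets converges to that of $P(\varphi)_2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a two-sided comparison, uniform in the volume, between Kac ferromagnets on $\mathbb Z^2$ near a mean-field critical or multicritical point and the continuum $P(\varphi)_2$ theory. It determines the true critical temperature of the Kac–Ising model up to an error $\gamma^4\log^C(1/\gamma)$. It also determines the phase boundary of the Kac–Blume–Capel model, including in the tricritical window of Shen and Weber. Finally, it shows that lattice critical points converge to the continuum critical point, and that the phase transition of every even $P(\varphi)_2$ theory is sharp.

## 1. Introduction and results

Consider the Ising model on $\mathbb Z^2$ with a Kac interaction of range $\gamma^{-1}$, normalised so that the mean-field critical inverse temperature is $1$. The following is known about this model and its relatives.

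- Cassandro, Marra and Presutti [CMP1] proved $\beta_c>1+b\gamma^2\log\gamma^{-1}$ for every $b$ below an explicit constant, and obtained a field-theory limit at large mass. To my knowledge, the known upper bounds have the form $\beta_c\le1+\gamma^a$ with $a<2$ [BZ, CMP2].
- Mourrat and Weber [MW] proved that the Glauber dynamics converges to $\Phi^4_2$ in a window around $\beta=1+\frac{\gamma^2}{2\pi}\log\gamma^{-1}$. Hairer and Iberti [HI] deduced convergence of the Gibbs measures.
- Shen and Weber [SW] found $\Phi^4_2$ and $\Phi^6_2$ windows for the Blume–Capel model, and Iberti [I] treated $\Phi^{2n}_2$.

The limits in [MW, HI, SW, I] are taken on a fixed macroscopic torus, where there is no phase transition. They do not show that the transition of the infinite system occurs inside these windows, or that it occurs at the critical point of the field theory. For the quartic theory both statements are predicted in physics [PRV, PV]. We prove them at multicritical points of every order.

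### 1.1 The models

Fix $n\ge2$. Let $P=\sum_{k=1}^na_k\varphi^{2k}$ with $a_n>0$, and write ${:}P{:}_c=e^{-c\partial^2/2}P$.

**Continuum.** On the square torus of side $\Lambda\ge1$, the $P(\varphi)_2$ measure has density proportional to $\exp(-\int{:}P(\varphi)-\varphi^2/2{:})$ with respect to the Gaussian measure of covariance $(1-\Delta)^{-1}$. Wick ordering refers to the mass-one free field on $\mathbb R^2$.

**Lattice.** The model $\mathrm{Lat}_\varepsilon(P)$ has density proportional to
$$\exp\Big(-\tfrac12\sum_{\text{edges }xy}(\varphi_x-\varphi_y)^2-\varepsilon^2\sum_x{:}P{:}_{c_\varepsilon}(\varphi_x)\Big),\qquad c_\varepsilon=(\varepsilon^2-\Delta_{\mathbb Z^2})^{-1}(0).$$

**Kac.** A *kernel of range $\ell$* is an even probability distribution $J$ on $\mathbb Z^2\setminus\{0\}$ with $\sum_x J(x)x_ix_j=2\ell^2\delta_{ij}$ such that, for a fixed $C_0$,
$$J\le C_0\ell^{-2},\qquad J(x)=0\ \text{ for }|x|>C_0\ell,\qquad 1-\hat J(p)\ge C_0^{-1}\min(\ell^2|p|^2,1)\ \text{ on }[-\pi,\pi]^2. \tag{K}$$
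Examples are the nearest-neighbour kernel and the uniform distribution on a punctured square. The kernels of [MW, SW] are also examples, with $\ell=\gamma^{-1}+O(1)$. They are $J(x)\propto\mathfrak K(\gamma x)$, where $\mathfrak K$ is a radial, compactly supported $C^2$ probability density with $\int|x|^2\mathfrak K=4$. Set
$$\mathfrak c=\mathfrak c(J,\varepsilon)=\ell^2\sum_{k\ge1}(1-\varepsilon^2\ell^2)^kJ^{*k}(0),\qquad W={:}P{:}_{\mathfrak c}=\sum_kW_k\varphi^{2k}.$$

A *multicritical family* consists of even probability measures $\rho_b$ with uniformly bounded supports, indexed by $b$ near $0\in\mathbb R^{n-1}$. We require that $V_b(y)=y^2/2-\log\int e^{y\sigma}\rho_b(d\sigma)$ is smooth in $(b,y)$, that its derivatives grow at most polynomially in $y$, and that
$$V_b(y)=\sum_{k=1}^{n-1}b_ky^{2k}+y^{2n}v(b,y),\qquad v(0,0)=a_n,\qquad V_0'>0\text{ on }(0,\infty),$$
with $v$ smooth. The model $\mathrm{Kac}(P)$ is
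$$\exp\Big(\tfrac12\sum_{x,y}J(x-y)\sigma_x\sigma_y\Big)\prod_x\rho_b(d\sigma_x),\qquad\varepsilon=\ell^{-n},\quad b_k=\ell^{2k-2n}W_k,\quad\varphi=\ell\sigma .$$

**Observables.** For a discrete model on a torus of side $\Lambda/\varepsilon$, place the site $x$ at $\varepsilon x$ and read $\int$ as $\varepsilon^2\sum$. Define
$$f(h)=\frac{h^2}2+\Lambda^{-2}\log\big\langle e^{h\int\varphi}\big\rangle,\qquad\chi=1+\int w(x)\langle\varphi(0)\varphi(x)\rangle\,dx .$$
Here $w>0$ is any even function on the torus such that $w(0)=1$ and $\log w$ is $1$-Lipschitz.

The spontaneous magnetisation $m^*$ is the right derivative of $\lim_{\Lambda\to\infty}f$ at $h=0$. A polynomial as subscript denotes the continuum model. Its critical value is
$$t_c(P)=\inf\{t:\ m^*_{P-t\varphi^2/2}>0\}.$$
For quartic $P$ this is finite [GJS, GJ]. Finiteness is used only in Corollary B(a).

### 1.2 Results

**Theorem A.** Let $a_1,\dots,a_{n-1}$ range over a bounded set. There is a constant $C$ with the following property. Let either

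- $\mathfrak m=\mathrm{Kac}(P)$ with $\ell$ large, and $\delta=\ell^{-2}(\log\ell)^C$; or
- $\mathfrak m=\mathrm{Lat}_\varepsilon(P)$ with $\varepsilon$ small, and $\delta=\varepsilon(\log\varepsilon^{-1})^C$.

Then for **all** $\Lambda\ge1$ in $\varepsilon\mathbb N$, all $h\in[0,1]$ and all $w$,
$$f_{P+\delta\varphi^2}(e^{-\delta}h)\le f_{\mathfrak m}(h)\le f_{P-\delta\varphi^2}(e^{\delta}h),\qquad e^{-2\delta}\chi_{P+\delta\varphi^2}\le\chi_{\mathfrak m}\le e^{2\delta}\chi_{P-\delta\varphi^2}.$$
In particular,
$$e^{-\delta}m^*_{P+\delta\varphi^2}\le m^*_{\mathfrak m}\le e^{\delta}m^*_{P-\delta\varphi^2}. \tag{1}$$

The Blume–Capel model has spins $s_x\in\{0,\pm1\}$, with a priori probability $q/2$ for each of $\pm1$, and weight $\exp(\frac\beta2\sum J(x-y)s_xs_y)$. The case $q=1$ is the Ising model. In the notation of [SW], $q=2a/(1+2a)$.

**Corollary B (phase boundary).**

(a) Let $1/3<q\le1$ and $g=(3q-1)/(2q)$. The critical inverse temperature on $\mathbb Z^2$ satisfies
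$$q\beta_c=1+\ell^{-2}\big[g\,\mathfrak c(J,\ell^{-2})+t_c(g\varphi^4/12)\big]+O(\ell^{-4}\log^C\ell).$$
In particular, for the Kac–Ising model of [MW],
$$\beta_c=1+\gamma^2\Big[\frac1{2\pi}\log\frac1\gamma+\int_{\mathbb R^2}\Big(\frac{\hat{\mathfrak K}(p)^2}{1-\hat{\mathfrak K}(p)}-\frac{\mathbf 1_{|p|\le1}}{|p|^2}\Big)\frac{dp}{4\pi^2}+t_c\Big(\frac{\varphi^4}{12}\Big)+o(1)\Big].$$

(b) Let $g,t$ be bounded and $\mathfrak c=\mathfrak c(J,\ell^{-3})$. Define $(\beta,q)$ near $(3,1/3)$ by
$$\beta^2q(3q-1)=\ell^{-2}(2g-3\mathfrak c),\qquad\beta q-1=\ell^{-4}\big(t+g\mathfrak c-\tfrac34\mathfrak c^2\big).$$
Put $t_g=t_c(\varphi^6/120+g\varphi^4/12)$. The model on $\mathbb Z^2$ has $m^*=0$ if $t<t_g-2\delta$, and $m^*>0$ if $t>t_g+2\delta$.

The window in (b) is the tricritical window of [SW], up to a finite change of Wick ordering.

**Corollary C (lattice critical points and sharpness).**

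(a) For bounded $t$, the model $\mathrm{Lat}_\varepsilon(P-t\varphi^2/2)$ has $m^*=0$ if $t<t_c(P)-2\delta$, and $m^*>0$ if $t>t_c(P)+2\delta$.

(b) For every $t<t_c(P)$, the continuum theory with polynomial $P-t\varphi^2/2$ has an exponentially decaying two-point function. Precisely, for some $\mu>0$,
$$\sup_{R}\ \limsup_{\Lambda\to\infty,\ \Lambda\in\mathbb N}\ \int_{|x|\le R}e^{\mu|x|}\langle\varphi(0)\varphi(x)\rangle\,dx<\infty .$$

These results locate the phase boundary. They do not determine the order of the transition.

### 1.3 Method

We join the Kac model to the continuum by a chain of ferromagnets. Along the chain, a small change of the mass outweighs every cutoff effect, uniformly in the volume and the field. Comparing derivatives in this way is an idea of Aizenman and Grimmett [AG]. Here the comparison may lose only powers of $\log\varepsilon^{-1}$. Proposition 4 achieves this using:

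1. a second-order analogue of Newman's covariance inequality [N], proved with Ginibre's duplicated variables [G] (see also [EHL]);
2. a large-field bound under arbitrary boundary conditions, using the splitting of [DD] in the spirit of [MoW];
3. a Harnack inequality for the response of the two-point function.

The interpolation is a discrete-spin version of Polchinski's equation [P].

Theorem A uses the FKG inequality and two classical facts [GRS, GJ, LP]. The infinite-volume pressures exist. On a fixed torus, $\mathrm{Lat}_\varepsilon(P)$ converges to the continuum measure, together with moments and exponential moments of smeared fields.

## 2. Admissible models and a covariance inequality

From now on $\varepsilon$ is small and $J$ has range $\ell\le\varepsilon^{-1/2}$. Constants $c,C$ never depend on $\varepsilon,\ell,h,w$ or the torus. We enlarge $C_0$ once so that it covers all kernels used below. Put
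$$L=\log\varepsilon^{-1},\quad M=L^3,\quad D=\ell^{-2},\quad\kappa=\varepsilon^2\ell^2\le\varepsilon,\quad\eta=\kappa M^{2n-2},\quad r=\ell\eta^{-1/2}=\varepsilon^{-1}M^{1-n}.$$
We work on a possibly tilted square torus $\mathbb T=\mathbb Z[i]/N\mathbb Z[i]$, where $N\in\mathbb Z[i]$ and $|N|\ge1/\varepsilon$. Kernels are identified with convolution operators.

An *average at $x$* is a linear function $X=\sum_yX(y)\varphi_y$ with $|X(y)|\le C_0\ell^{-2}$, supported in $|y-x|\le C_0\ell$. Both $u_x=(J\varphi)_x$ and $\ell^{-2}\varphi_x$ are averages.

Write $A_\omega=D(1-\omega J)$. For $1/2\le\omega\le1-\kappa$, condition (K) and Plancherel's identity give, on $\mathbb T$ or $\mathbb Z^2$,
$$\hat A_\omega(p)\ge c\min(|p|^2+\varepsilon^2,D),\qquad(X,A_\omega^{-1}X)\le CL. \tag{2}$$
Since $\mathfrak c=(1-\kappa)^2(J,A_{1-\kappa}^{-1}J)$, we get $0\le\mathfrak c\le CL$ and $|W_k|\le CL^{n-k}$.

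For even probability measures $\rho_x$ and fields $\mathbf h\in[-2,2]^{\mathbb T}$, let $\langle\cdot\rangle_{\mathbf h}$ denote expectation under
$$\mathcal Z(\mathbf h)^{-1}\exp\Big(\tfrac D2(\varphi,J\varphi)+\varepsilon^2(\mathbf h,\varphi)\Big)\prod_x\rho_x(d\varphi_x).$$
Define $U_x$, $m_x$ and $\tilde u_x$ by
$$\log\int e^{Du\varphi}\rho_x(d\varphi)=\tfrac12Du^2-\varepsilon^2U_x(u),\qquad m_x(u)=u-\kappa U_x'(u),\qquad\tilde u_x=u_x+\kappa h_x .$$
Since $J(0)=0$, the conditional law of $\varphi_x$ given the other spins has mean $m_x(\tilde u_x)$ and $(j+1)$-th cumulant $\ell^{2j}m_x^{(j)}(\tilde u_x)$. Write $\xi_x=\varphi_x-m_x(\tilde u_x)$.

We use two kinds of model, each with weights $\theta_x$.

- *Homogeneous:* $\rho_x$ is independent of $x$, and $\theta_x=1$.
- *Staggered:* $J$ is nearest-neighbour, $\mathbb T$ is bipartite, and $\rho_x,\theta_x$ depend only on the parity of $x$, with $\theta_{\rm even}=2-\theta_{\rm odd}\in[1,2]$.

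Such a model is *admissible* for $P$ with accuracy $\tau\le1$ if:

- **(A1)** $m_x'\le C$ on $\mathbb R$;
- **(A2)** $U_x'-\theta_xW'$ has $C^{2n+2}$ norm at most $\tau$ on $[-M^2,M^2]$;
- **(A3)** $U_x'(u)\ge c\theta_xM^{2n-2}u$ for $u\ge M$.

By (A1), $\xi_x$ is conditionally sub-Gaussian with variance proxy $C\ell^2$. Hence $U_x$ and each of its derivatives are bounded by $\varepsilon^{-C}(1+|u|)^2$. By (A3), the Gibbs measure is well defined and has Gaussian tails.

**The response functional.** Fix $h\in[0,2]$. For a function $\Psi(\mathbf h)$, let $\mathcal L\Psi$ be one of
$$\text{(I)}\quad\Psi(h\mathbf 1)-\Psi(0),\qquad\qquad\text{(II)}\quad\frac{h^2}2\sum_{x,y}w(\varepsilon(x-y))\,\partial_x\partial_y\Psi(0).$$
Set
$$\mathsf p=\frac{\mathcal L\log\mathcal Z}{\varepsilon^2|\mathbb T|},\qquad\nu[G]=\mathcal L\langle G(\varphi,\mathbf h)\rangle_{\mathbf h}.$$
The quantity $\mathsf p+h^2/2$ equals $f(h)$ in case (I) and $h^2\chi/2$ in case (II). We call it $f(h)$ in both cases and treat them together. Note that $\nu$ annihilates constants.

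Let $(z_i)$ list all the coordinates $\varphi_x$ and $h_x$. Call $G$ *even* if $G(-z)=G(z)$.

**Lemma 1.** We have $\nu[z_iz_j]\ge0$. If $G$ is even and $C^2$, with $|\partial_i\partial_jG|\le b_{ij}=b_{ji}$, then
$$|\nu[G]|\le\tfrac12\sum_{i,j}b_{ij}\,\nu[z_iz_j].$$

*Proof.* It suffices to prove $\nu[G]\ge0$ when all second derivatives of $G$ are bounded and nonnegative. One then applies this to $z_iz_j$ and to $\frac12\sum b_{ij}z_iz_j\pm G$.

Put $G_0=G(\cdot,0)$. We first show that
$$\mathrm{Cov}_{\mathbf h}(\varphi_x,G_0)\ge0\quad\text{for }\mathbf h\ge0. \tag{3}$$
Write two independent copies of the field as $\varphi^+\pm\varphi^-$. Given all the moduli $|\varphi^\pm_y|$, the signs of $\varphi^+$ and of $\varphi^-$ are independent Ising ferromagnets. The first has a nonnegative field and the second has zero field. The covariance equals $\mathbb E[\varphi_x^-H]$, where
$$H=G_0(\varphi^++\varphi^-)-G_0(\varphi^+-\varphi^-).$$
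The function $H$ is odd in $\varphi^+$, and each $\partial H/\partial\varphi_y^+$ is increasing in $\varphi^-$. Average $\varphi_x^-H$ over the signs of $\varphi^-$. The result is odd in $\varphi^+$, and by FKG it is increasing in $\varphi^+$. An odd increasing function has nonnegative mean in a nonnegative field, again by FKG. This proves (3).

The functions $G_x=\partial_{h_x}G(\cdot,0)$ are odd and increasing. In case (I), $G(\varphi,h\mathbf 1)\ge G_0+h\sum_xG_x$. Hence $\nu[G]\ge\langle G_0\rangle_{h\mathbf 1}-\langle G_0\rangle_0\ge0$ by (3).

In case (II), at $\mathbf h=0$,
$$\partial_{h_x}\partial_{h_y}\langle G\rangle=\langle\partial_{h_x}\partial_{h_y}G\rangle+\varepsilon^2\langle\varphi_xG_y+\varphi_yG_x\rangle+\varepsilon^2\partial_{h_y}\mathrm{Cov}_{\mathbf h}(\varphi_x,G_0).$$
The first term is nonnegative by hypothesis and the second by FKG. The third is nonnegative by (3), because the covariance vanishes at $\mathbf h=0$. ∎

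Let $\mathrm{av}_x$ denote the mean over $\mathbb T$. Define
$$K(z)=\mathrm{av}_x\,\nu[u_xu_{x+z}],\qquad\mathcal K=K(0)+\mathrm{av}_x\,\nu[h_x\varphi_x]+h^2=K(0)+hf'(h). \tag{4}$$
Let $\lambda=\lambda_0/r$, with a constant $\lambda_0\ge1$ chosen in Section 4, and put
$$\mathcal N=\mathcal K+\sup_zK(z)e^{-\lambda|z|}<\infty .$$

A *variable at $x$* is either an average at $x$ or the field $h_x$. Let $\bar X$ be $X$ with its coefficients replaced by their absolute values. For variables $X,X'$ at $x,y$,
$$\nu[\bar X\bar X']\le Ce^{\lambda|x-y|}\mathcal N,\quad\text{and }\mathcal N\text{ can be replaced by }\mathcal K\text{ if one variable is a field.} \tag{5}$$
Indeed, an average at $x$ is dominated coefficientwise by $C\ell^{-2}\sum_{|x'-x|\le2C_0\ell}u_{x'}$. By positivity, the value on a parity class is at most twice the mean over $\mathbb T$. For fields, the Lipschitz condition on $w$ gives $\nu[h_x\varphi_y]\le e^{\varepsilon|x-y|}\nu[h_y\varphi_y]$ and $\nu[h_xh_y]\le e^{\varepsilon|x-y|}h^2$.

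## 3. Large fields

In this section and the next, the model is admissible. Put $R=L^2r$.

**Lemma 2.** Consider the Gibbs measure in $B\subset\mathbb T$ with boundary spins of modulus at most $T$. Let $X$ be an average at $x$, supported in $B$. For all $M'\ge M$,
$$\mathbb P\big(|X|>C_1(M'+T)\big)\le\exp(-cM'^2/L).$$
If $\mathrm{dist}(x,B^c)\ge R$, then $T$ may be replaced by $\varepsilon^{10}T$.

*Proof.* Start from equilibrium and resample the spins of $B$ in a fixed cyclic order. An update reads $\varphi_y\leftarrow m_y(\tilde u_y)+\xi$. The innovations $\xi$ are martingale differences with variance proxy $C\ell^2$. Write $\varphi=Z+v$, where $Z$ vanishes initially and outside $B$, and is updated by
$$Z_y\leftarrow(1-\kappa)(JZ)_y+\xi .$$

*The linear part.* At any time, $X(Z)=\sum_i\alpha_i\xi_i$ with deterministic $\alpha_i$. If the innovations were independent $N(0,\ell^2)$ variables, the recursion would be the Gibbs sampler for the Gaussian measure whose precision matrix is $A_{1-\kappa}$ restricted to $B$. Starting that sampler in equilibrium only adds variance. So (2) gives $\ell^2\sum_i\alpha_i^2\le CL$, and therefore
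$$\mathbb P(|X(Z)|>a)\le2e^{-ca^2/L}\quad\text{for all }a>0. \tag{6}$$

*The remainder.* Put $\eta_y=c\theta_y\eta$. By monotonicity of $m_y$ and (A3),
$$m_y(u)\le(1-\eta_y)\max(u,M')\quad\text{for all }u.$$
Write $z=(JZ)_y$ and $\zeta=(|z|-M')_+$. The updated value of $v_y$ is at most
$$(1-\eta_y)\max\big((Jv)_y+z,M'\big)-z+\kappa(2+|z|)\ \le\ 2M'+(1-\eta_y)\big((Jv)_y-2M'\big)_++2\kappa M'+2\zeta .$$
The same holds for $-v$. Thus $\bar v=(|v|-2M')_+$ satisfies
$$\bar v_y^{\rm new}\le(1-\eta_y)(J\bar v)_y+2\kappa M'+2\zeta .$$

Iterate this inequality backwards in time. This produces a $J$-random walk, stopped when it leaves $B$ or reaches the initial time. Each step goes back by at most one sweep. After $k$ steps the accumulated factor is at most $(1-c\eta)^{\lfloor k/2\rfloor}$; in the staggered case this holds because the walk alternates parity. There are four contributions.

- The initial condition contributes a term whose mean tends to $0$ with the number of sweeps.
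- The terms $2\kappa M'$ contribute at most $C\kappa M'/\eta\le M'$.
- The terms $2\zeta$ have total mean at most $\varepsilon^{-3}e^{-cM'^2/L}$, by (6).
- The boundary contributes at most $T$.

If $\mathrm{dist}(y,B^c)\ge R/2$, Hoeffding's maximal inequality shows that the walk leaves $B$ within $L^2/\eta$ steps with probability at most $Ce^{-cL^2}$. After that many steps the accumulated factor is at most $e^{-cL^2}$. In this case the boundary contributes at most $\varepsilon^{10}T$.

Apply Markov's inequality, a union bound over the support of $X$, and (6). Powers of $\varepsilon^{-1}$ are absorbed because $M'^2/L\ge L^5$. ∎

A *local observable* is a function $G=F(X_1,\dots,X_k)$ of a bounded number of variables, located at $x_1,\dots,x_k$. We require that $F$ is even and $C^2$, and that $F$ and its first two derivatives are bounded by $\varepsilon^{-C}(1+|X|)^C$. Let $\operatorname{diam}G$ be the diameter of $\{x_i\}$. Let $\|G\|$ be the supremum of the moduli of the second derivatives of $F$ on the region where all the averages have modulus at most $4C_1M$.

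The next lemma bounds the large-field error by a multiple of $\mathcal N$. An absolute error would not suffice, since $h$ may be arbitrarily small.

**Lemma 3.** With $C$ independent of $\lambda_0$, and for $\varepsilon$ small depending on $\lambda_0$,
$$|\nu[G]|\le C\|G\|\sum_{i,j}\nu[\bar X_i\bar X_j]+\varepsilon^{100}e^{\lambda\operatorname{diam}G}\,\mathcal N .$$

*Proof.* Assume $F(0)=0$. Let $\phi:\mathbb R\to[0,1]$ be smooth and even, equal to $1$ on $[-1,1]$ and to $0$ outside $[-2,2]$. Put $G'=G\prod_i\phi(X_i/(2C_1M))$, with the product taken over the averages. Since $\nabla F(0)=0$, the second derivatives of $G'$ in the variables $X_i$ are at most $C\|G\|$. Lemma 1 bounds $|\nu[G']|$ by the first term.

Let $B_j$ be the set of sites within distance $3(j+1)R$ of $\{x_i\}$. Let $\partial B_j$ be the set of sites outside $B_j$ within distance $C_0\ell$ of it. For $j\ge0$, put
$$T_j=2^j\varepsilon^{-2},\qquad\phi_j=\prod_{y\in\partial B_j}\phi(\varphi_y/T_j),\qquad G^{(j)}=(G-G')\prod_{i<j}(1-\phi_i).$$
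Eventually $\partial B_j$ is empty, so $G-G'=\sum_jG^{(j)}\phi_j$ is a finite sum.

Let $H_j$ be the conditional expectation of $G^{(j)}$ given the spins outside $B_j$. It is an even function of the spins in $\partial B_j$ and the fields in $B_j$, defined for all real boundary values. Moreover $\nu[G^{(j)}\phi_j]=\nu[H_j\phi_j]$.

On the support of $\phi_j$, the boundary spins have modulus at most $2T_j$. The function $G^{(0)}$ vanishes unless some $|X_i|>2C_1M$. For $j\ge1$, $G^{(j)}$ vanishes unless $|\varphi_y|>T_{j-1}$ for some $y\in\partial B_{j-1}$. By Lemma 2 with $M'=2^jM$, these events have conditional probability at most $\exp(-c4^jL^5)$. Lemma 2 also bounds the conditional moments of every spin in $B_j$ by powers of $2^j/\varepsilon$.

The derivatives of $H_j$ are joint cumulants of $G^{(j)}$, or of its field derivatives, with linear functions of the spins. By Hölder's inequality, all second derivatives of $H_j\phi_j$ are therefore at most $(2^j/\varepsilon)^C\exp(-c4^jL^5)$. Lemma 1 and (5) give
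$$|\nu[H_j\phi_j]|\le(2^j/\varepsilon)^C\exp\big(-c4^jL^5+8\lambda_0(j+1)L^2\big)\,e^{\lambda\operatorname{diam}G}\,\mathcal N .$$
Sum over $j$. ∎

## 4. The mass term dominates every local observable

**Proposition 4.** For a suitable constant $\lambda_0$, we have $\mathcal N\le C\mathcal K$. Consequently, every local observable satisfies
$$|\nu[G]|\le C\big(\|G\|+\varepsilon^{100}\big)\,e^{\lambda\operatorname{diam}G}\,\mathcal K. \tag{7}$$

*Proof.* Conditioning on all spins but $\varphi_x$ gives $\langle\xi_xu_y\rangle=\ell^2J(y-x)\langle m_x'(\tilde u_x)\rangle$. Hence
$$\nu[\varphi_xu_y]-\nu[u_xu_y]=\kappa\,\nu\big[(h_x-U_x'(\tilde u_x))u_y-\ell^2J(y-x)U_x''(\tilde u_x)\big].$$
By (A2), the observable on the right has norm at most $CM^{2n-2}$. Apply Lemma 3 and (5), average over translations, and convolve with $J$. With $E(z)=(\mathcal K+\varepsilon\mathcal N)e^{\lambda|z|}$, this gives $|K-JK|\le C\eta(JK+E)$. Since $\eta$ is small,
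$$|K-JK|\le C_2\eta\,(K+E)\quad\text{on }\mathbb Z^2,$$
where $C_2$ does not depend on $\lambda_0$. Below, $C'$ may depend on $\lambda_0$.

Let $\pi_t=e^{t(J-1)}$. For $t\le2/\eta$ we have $\sum_x\pi_t(x)e^{2\lambda|x|}\le C'$. Gronwall's inequality for $t\mapsto\pi_t*K$ gives
$$K\le e^{C_2}\,\pi_{1/\eta}*K+C'E,\qquad\pi_{2/\eta}*K\le e^{2C_2}K+C'E. \tag{8}$$

Fourier inversion and (K) give a local limit theorem. For $k=1,2$, uniformly in $x$ as $\varepsilon\to0$,
$$r^2\pi_{k/\eta}(x)=(4\pi k)^{-1}e^{-|x|^2/(4kr^2)}+o(1).$$
Here the frequencies $|p|\ge1/\ell$ contribute $O(r^2e^{-c/\eta})$, and dominated convergence handles the rest. So for any fixed $a$ and all small $\varepsilon$,
$$\pi_{1/\eta}(x-y)\le3\pi_{2/\eta}(x)\qquad\text{for }|y|\le r,\ |x|\le ar.$$
Choose $a$, depending on $\lambda_0$, so that $e^{C_2}\sum_{|x|>ar}\pi_{1/\eta}(x-y)e^{\lambda|x|}\le1/8$. Then (8) yields, for $|y|\le r$,
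$$K(z+y)\le3e^{3C_2}K(z)+\big(\tfrac14\mathcal N+C'\mathcal K\big)e^{\lambda|z|}.$$

Fix $\lambda_0$ so that $3e^{3C_2-\lambda_0/2}\le1/4$. Every site is of the form $z+y$ with $|y|\le r$, where either $z=0$ or $|z|\le|z+y|-r/2$. It follows that $\mathcal N\le\frac12\mathcal N+C\mathcal K$. Now (7) follows from Lemma 3 and (5). ∎

## 5. Interpolation

Let $0\le\delta\le1$ and $P_s=P-s\delta\varphi^2$ for $s\in[0,1]$. A dot denotes $\partial_s$.

An *admissible path* is a family of models, admissible for $P_s$ with accuracy $\tau$, whose functions $U_x$ are continuously differentiable in $s$. We require that $\partial_s(U_x'-\theta_xW')$ also obeys the bound in (A2). We also require that $\dot U_x$ and its first two derivatives are at most $\varepsilon^{-C}(1+|u|)^C$. The path must be of one of two types.

- **(H)** The models are homogeneous, and $D(1-J)$ is affine in $s$, between kernels $J_0,J_1$ of comparable range. The intermediate $J$ is a convex combination of $J_0$ and $J_1$, and has range $D^{-1/2}$.
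- **(S)** The models are staggered, and $\theta_x$ is affine in $s$.

**Proposition 5.** Along an admissible path,
$$\dot{\mathsf p}=\delta K(0)+O\big(L^C(\tau+\varepsilon)\big)\mathcal K. \tag{9}$$
Hence there is $C_3$ such that, if $\delta\ge L^{C_3}(\tau+\varepsilon)$, then $f_0(h)\le f_1(e^\delta h)$ for $0\le h\le2e^{-\delta}$.

*Proof.* By (4), estimate (9) gives
$$\frac d{ds}f_s(e^{\delta s}h)=\big(\delta+O(L^C(\tau+\varepsilon))\big)\mathcal K .$$
So it suffices to prove (9). Write $\approx$ for equality up to the error in (9).

**Integration by parts.** Take $\omega=1-L^4\eta$. By the definition of $\xi$,
$$(A_\omega\varphi)_y=D\xi_y+\varepsilon^2Y_y,\qquad Y_y=h_y-U_y'(\tilde u_y)+L^4M^{2n-2}u_y. \tag{10}$$
Let $e$ be a neighbour of $0$. Let $G$ be an odd polynomial in $u_0,u_e,h_0$ of degree less than $2n$, with coefficients $O(L^C)$. The cumulant expansion in the spin $\varphi_y$ is finite and exact:
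$$D\langle\xi_yG\rangle=\langle\partial_{\varphi_y}G\rangle-\varepsilon^2\sum_{j\ge1}\frac1{j!}\big\langle U_y^{(j+1)}(\tilde u_y)\,(\ell^2\partial_{\varphi_y})^jG\big\rangle .$$
Since $\ell^2J\le C$, estimate (7) gives
$$\nu[(A_\omega\varphi)_yG]=\nu[\partial_{\varphi_y}G]+O\big(\varepsilon^2L^Ce^{\lambda|y|}\big)\mathcal K. \tag{11}$$

For $|k|\le cL^2/r$ we have $\sum_yJ(y)e^{k\cdot y}\le1+(1-\omega)/2$. By the Neumann series, the kernels of $A_\omega^{-1}$ and $A_\omega^{-2}$ are at most $\varepsilon^{-C}e^{-cL^2|y|/r}$. So the region $|y|>r$ contributes $O(\varepsilon^{100})$ to all kernel sums below, even with the weight $e^{\lambda|y|}$. For the same reason, periodising these kernels has a negligible effect.

**Type (S).** Since $\theta_0+\theta_e=2$,
$$\dot{\mathsf p}=-\tfrac12\nu[\dot U_0(\tilde u_0)+\dot U_e(\tilde u_e)]\approx\delta K(0)-\tfrac12\dot\theta_0\,\nu[W(u_0)-W(u_e)]+\tfrac12\delta(\theta_0-1)\,\nu[u_0^2-u_e^2].$$
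It remains to show that $\nu[H]\approx0$ for every even antisymmetric polynomial $H(u_0,u_e)$ of degree at most $2n$ with coefficients $O(L^C)$.

Write $H=(u_0-u_e)G$ with $G$ symmetric. We have
$$u_0-u_e=\sum_yS(y)(A_\omega\varphi)_y,\qquad S=A_\omega^{-1}\big(J-J(\cdot-e)\big).$$
Here $|\hat S(p)|\le C/(|p|+\varepsilon)$. Cauchy–Schwarz gives $\sum_y|S(y)|e^{\lambda|y|}\le Cr\sqrt L\le1/\varepsilon$. By (11), with $C_\omega=J^2A_\omega^{-1}$,
$$\nu[H]\approx\big(C_\omega(0)-C_\omega(e)\big)\,\nu[\partial_1G-\partial_2G].$$
The prefactor is $O(L)$. The polynomial $\partial_1G-\partial_2G$ is even and antisymmetric, and has lower degree than $H$. Induction on the degree proves the claim.

**Type (H).** Put
$$Q=\partial_s\big(D(1-J)\big),\qquad d=\dot D/D=O(1),\qquad S_1=QA_\omega^{-1},\qquad S_2=QA_\omega^{-2}.$$

*Kernel bounds.* The second moments of $DJ$ do not depend on $s$. So for $|p|\le1/\ell$ we have $|\hat Q|\le C\ell^2|p|^4$ and $|\nabla\hat Q|\le C\ell^2|p|^3$. Also $|\hat Q|\le CD$ everywhere. By (2), $|\hat S_1|\le C$, $|\hat S_2|\le C\ell^2$, and
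$$|\nabla\hat S_2|\le C\ell^2\Big(\frac{\mathbf 1_{|p|\le1/\ell}}{|p|+\varepsilon}+|\nabla\hat J_0|+|\nabla\hat J_1|\Big).$$
Plancherel's identity gives $\sum_y|y|^2S_2(y)^2\le C\ell^4L$. Apply Cauchy–Schwarz on $0<|y|\le r$, and use $S_1=A_\omega S_2$. This gives
$$\sum_y\big(|S_1(y)|+\ell^{-2}|S_2(y)|\big)e^{\lambda|y|}\le CL. \tag{12}$$
We have $S_1=\ell^2Q+\omega JS_1$, $S_2=\ell^2S_1+\omega JS_2$ and $\ell^2Q(0)=d$. Hence
$$S_1(0)=d+\omega(JS_1)(0),\qquad\Gamma(\omega):=S_2(0)-d\ell^2=\omega\ell^2(JS_1)(0)+\omega(JS_2)(0). \tag{13}$$
By (12), the last two terms are $O(L)$.

*The Wick constant.* We claim that
$$\dot{\mathfrak c}=-\Gamma(\omega)+O(\varepsilon L^C). \tag{14}$$
Let the resolvent parameter vary in $[\omega,1-\kappa]$. In Fourier variables, the derivative of $\Gamma(\omega)/\omega$ is
$$\int\frac{\hat J^2}{1-\omega\hat J}\,(\ell^2\hat S_1+2\hat S_2)\,\frac{dp}{4\pi^2}=O(L),$$
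by (2). So $\Gamma(\omega)=\Gamma(1-\kappa)+O(\varepsilon L^C)$.

Next, $\mathfrak c=A_{1-\kappa}^{-1}(0)-\ell^2$ and $A_{1-\kappa}=D(1-J)+\varepsilon^2J$. Therefore
$$\dot{\mathfrak c}=-\Gamma(1-\kappa)-\varepsilon^2\ell^4\int\partial_s\hat J\,\Big[\big(1-(1-\kappa)\hat J\big)^{-2}-1\Big]\frac{dp}{4\pi^2},$$
where the $-1$ may be inserted because $\dot J(0)=0$. On $|p|\le1/\ell$, use $|\partial_s\hat J|\le C\ell^2|p|^2$. Elsewhere the integrand is at most $C(|\hat J_0|^2+|\hat J_1|^2)$. The integral is thus $O(L\ell^{-2})$, which proves (14).

*The derivative of the pressure.* Let $\psi(b)=\ell^2b^2/2-\varepsilon^2U(\ell^2b)$ be the log-Laplace transform of $\rho$. The partition function is multilinear in the single-site measures, so
$$\varepsilon^2\dot{\mathsf p}=\nu\big[\tfrac12\varphi_0\big((dD-Q)\varphi\big)_0+\dot\psi(D\tilde u_0)\big].$$
Here
$$\dot\psi(Du)=-\tfrac12dDu^2+\varepsilon^2d\,uU'(u)-\varepsilon^2\dot U(u).$$
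Replace $\varphi_0^2$ by its conditional expectation $m^2+\ell^2m'$. We obtain the exact identity
$$\dot{\mathsf p}=\nu\big[-\tfrac12\varepsilon^{-2}\varphi_0(Q\varphi)_0-\tfrac12d\ell^2U''+\tfrac12d\kappa U'^2-\dot U\big], \tag{15}$$
with $U$ evaluated at $\tilde u_0$. The term containing $\kappa U'^2$ is negligible by (7).

By translation invariance, $\nu[\varphi_0(Q\varphi)_0]=\nu[(A_\omega\varphi)_0(S_1\varphi)_0]$. Insert (10), and use $D\langle\xi_0\varphi_y\rangle=\mathbf 1_{y=0}\langle1-\kappa U''\rangle$. This gives
$$\varepsilon^{-2}\nu[\varphi_0(Q\varphi)_0]\approx-\ell^2S_1(0)\,\nu[U'']+\nu[Y_0(S_1\varphi)_0]. \tag{16}$$

In the last term we may replace $Y_0$ by the polynomial $\bar Y=h_0-W'(u_0)+L^4M^{2n-2}u_0$. To see this, write
$$(S_1\varphi)_0=d\varphi_0-\ell^2\big(\partial_s(DJ)\varphi\big)_0+\omega\sum_yS_1(y)u_y .$$
The first spin can be replaced by $m(\tilde u_0)$, since $Y_0-\bar Y$ does not depend on $\varphi_0$. The second term is a bounded multiple of an average. So (A2), (7) and (12) bound the error.

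Now use $S_1\varphi=S_2A_\omega\varphi$, together with (11) and (12):
$$\nu[\bar Y(S_1\varphi)_0]\approx\sum_yS_2(y)\,\nu[\partial_{\varphi_y}\bar Y]\approx-(JS_2)(0)\,\nu[W''(u_0)].$$
Substitute this and (16) into (15). By (13), the terms $d\ell^2\nu[U'']$ cancel, and the remaining coefficients are $O(L)$. Thus
$$\dot{\mathsf p}\approx\tfrac12\Gamma(\omega)\,\nu[W''(u_0)]-\nu[\dot W(u_0)].$$
Finally, $\dot W=-\frac12\dot{\mathfrak c}W''-\delta u^2+\text{const}$. So (14) gives (9). ∎

## 6. Proof of Theorem A

### 6.1 A family of single-site measures

Take $0\le\alpha\le\min(\varepsilon^{1/n},1/\ell)$ and $\theta'\in[0,2]$, with $\theta'=0$ unless $\ell\le1$. Let $\rho$ be the law of $\ell^2\alpha\sigma+\varphi'$, where $\sigma$ and $\varphi'$ are independent and:

- $\sigma$ has law $\rho_b$, with $b_k=\alpha^{2n-2k}W_k$;
- $\varphi'$ has the law $N(0,\varsigma^2)$ reweighted by $e^{-\theta'\varepsilon^2\tilde P}$.

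Here $\varsigma^2=\ell^2-\ell^4\alpha^2$ and $\tilde P={:}P{:}_{c'}$, where $c'=\mathfrak c+\ell^2+O(\varepsilon^2L)$. When $\alpha=0$, no multicritical family is needed.

**Lemma 6.** This measure satisfies (A1)–(A3) with $\theta=\varepsilon^{-2}\alpha^{2n}+\theta'$ and $\tau=\varepsilon^{2/n}L^C$. The regularity conditions for a path also hold, provided $|\dot\alpha|\le\varepsilon^{1/n}$, $|\dot\theta'|\le C$, and $c'-\mathfrak c-\ell^2$ is affine in $s$. If $\alpha\equiv0$, one can take $\tau=\varepsilon^2L^C$.

*Proof.* With $Z$ a standard Gaussian variable,
$$U(u)=\varepsilon^{-2}V_b(\alpha u)+U^\circ(D\varsigma^2u),\qquad U^\circ(u)=-\varepsilon^{-2}\log\mathbb E\,e^{-\theta'\varepsilon^2\tilde P(u+\varsigma Z)}+\text{const}.$$

(A1) The variable $\sigma$ is bounded. Since $\tilde P''\ge-CL^{n-1}$, every exponential tilt of $\varphi'$ is uniformly log-concave, with variance at most $2\varsigma^2$. This proves (A1). It also gives the growth bounds on $\dot U^\circ$, which is a tilted expectation of a polynomial. The growth bounds for $V_b$ hold by assumption.

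(A2) The first summand of $U$ equals
$$\varepsilon^{-2}\alpha^{2n}\Big(\sum_{1\le k<n}W_ku^{2k}+u^{2n}v(b,\alpha u)\Big).$$
Since $v$ is smooth and even in its second argument, $v(b,\alpha u)=a_n+O(\alpha^2L^C)$ for $|u|\le M^2$.

For the second summand, $\tilde P\ge-CL^n$, so we can expand the exponential. On the same range,
$$U^\circ(u)=\theta'\,\mathbb E\tilde P(u+\varsigma Z)+\text{const}+O(\varepsilon^2L^C).$$
When $\ell\le1$ we have $\mathbb E\tilde P(u+\varsigma Z)={:}P{:}_{c'-\varsigma^2}(u)=W(u)+O((\alpha^2+\varepsilon^2)L^C)$. These expansions can be differentiated in $u$ and $s$, using $\dot{\mathfrak c}=O(L)$ from (14).

(A3) We have $V_b'(y)\ge c\min(y^{2n-1},y)$ for $y\ge\alpha M$. For small $y$, this holds because $|b_k|\le C(\alpha^2L)^{n-k}$ and $L\ll M^2$. For the remaining $y$, it follows from $V_0'>0$, continuity in $b$, and boundedness of $\sigma$. This gives (A3) for the first summand, with weight $\varepsilon^{-2}\alpha^{2n}$.

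For the second summand, let $\theta'>0$ and $u\ge M/2$. Then $(U^\circ)'(u)=\theta'\,\mathbb E_u\tilde P'(\varphi')$, where the tilted law has mean $m^\circ=u-\varepsilon^2\varsigma^2(U^\circ)'(u)$ and bounded centred moments. If $m^\circ\le u/2$, then $(U^\circ)'(u)\ge cu/\varepsilon^2$. Otherwise $(m^\circ)^2\gg L$, and $\mathbb E_u\tilde P'\ge c(m^\circ)^{2n-1}$. In both cases $(U^\circ)'(u)\ge c\theta'M^{2n-2}u$. ∎

### 6.2 The chain of comparisons

Call two families of models $\mathfrak m(P),\mathfrak m'(P)$ *$\delta$-close* if there is $\delta'\in[0,\delta]$ such that
$$f_{\mathfrak m(P)}(h)\le f_{\mathfrak m'(P-\delta'\varphi^2)}(e^\delta h)\qquad(0\le h\le2e^{-\delta})$$
for all $P$ under consideration, and the same holds with $\mathfrak m$ and $\mathfrak m'$ exchanged.

These errors add along a chain. Their total below is $o(1)$, so it suffices to enlarge the bounded set of polynomials once. Each interpolation below can be run in both directions, so Proposition 5 gives closeness of its endpoints.

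**Step 1: shrinking the range.** The model $\mathrm{Kac}(P)$ is the case $\alpha=\varepsilon^{1/n}=1/\ell$, $\theta'=0$ of Lemma 6. Keep these values of $\alpha$ and $\theta'$. Pass from $J$ to the nearest-neighbour kernel through $O(L)$ uniform kernels on punctured squares, with decreasing and successively comparable ranges. Each step is a path of type (H). The total error is $\varepsilon^{2/n}L^C$.

**Step 2: changing the spin.** Keep the nearest-neighbour kernel, and set
$$\alpha=(1-s)\varepsilon^{1/n},\qquad\theta'=1-(1-s)^{2n},\qquad c'=c_\varepsilon .$$
This choice of $c'$ is allowed. Indeed, for any kernel of bounded range, the symbols of $D(1-J)+\varepsilon^2$ and $A_{1-\kappa}$ differ by $O(\varepsilon^2|p|^2)$. Hence
$$\big(D(1-J)+\varepsilon^2\big)^{-1}(0)=\mathfrak c+\ell^2+O(\varepsilon^2L). \tag{17}$$
The path is of type (H), ends at $\mathrm{Lat}_\varepsilon$, and has error $\varepsilon^{2/n}L^C$.

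**Step 3: changing the lattice spacing.** We show that $\mathrm{Lat}_\varepsilon$ on a bipartite torus is $\varepsilon L^C$-close to $\mathrm{Lat}_{\varepsilon'}$ on its even sublattice, where $\varepsilon'=\sqrt2\,\varepsilon$.

First follow the path of type (S) with $\alpha=0$, with $\theta'=1+s$ on even sites and $\theta'=1-s$ on odd sites. At its end the odd spins are conditionally Gaussian. Integrating out the spin at an odd site $y$ gives the factor
$$\exp\Big(\tfrac18\Big(\sum_{x\sim y}\varphi_x+\varepsilon^2h_y\Big)^2\Big).$$

The result is a homogeneous model on the even sublattice, which is a copy of $\mathbb Z^2$ with spacing $\varepsilon'$. It has $D'=3$. Its kernel $J'$ gives weight $1/6$ to nearest neighbours and $1/12$ to diagonal neighbours, so $\ell'^2=1/3$. Its single-site density is proportional to $\exp(-\frac32\varphi^2-\varepsilon'^2{:}P{:}_{c_\varepsilon})$. Moreover,
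$$\log\mathcal Z(\mathbf h)=\log\mathcal Z'\big(\tfrac12(\mathbf h+J\mathbf h)\big)+\tfrac18\varepsilon^4\sum_{y\text{ odd}}h_y^2+\text{const}.$$
In case (I) this gives $\mathsf p=\mathsf p'+\varepsilon^2h^2/16$. In case (II) it gives $\mathsf p=e^{O(\varepsilon)}\mathsf p'+\varepsilon^2h^2/16$, because $\log w$ is Lipschitz and two-point functions are nonnegative. So the two models are $C\varepsilon$-close.

The Schur complement of $\varepsilon^2-\Delta$ on the even sublattice is $4+\varepsilon^2-16J^2/(4+\varepsilon^2)$. Its symbol is
$$D'(1-\hat J')+\varepsilon'^2+O\big(\varepsilon^2(|p|^2+\varepsilon^2)\big).$$
With (17), this gives $c_\varepsilon=\mathfrak c(J',\varepsilon')+\ell'^2+O(\varepsilon^2L)$. So the new model is covered by Lemma 6. A path of type (H), with $\alpha=0$ and $\theta'=1$, takes it to $\mathrm{Lat}_{\varepsilon'}$.

**Step 4: the limit.** The torus $\mathbb Z[i]/N\mathbb Z[i]$ is the even sublattice of $\mathbb Z[i]/(1+i)N\mathbb Z[i]$. So Step 3 can be iterated towards smaller spacings on the same macroscopic torus. The errors are summable, and $\mathrm{Lat}_\varepsilon$ is $\varepsilon L^C$-close to $\mathrm{Lat}_{2^{-k}\varepsilon}$ for every $k$.

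By Lemma 1, $f$ for a lattice model increases when $a_1$ decreases. On the finest lattice we may therefore replace the accumulated shift $\delta'$ by $\delta$. Let $k\to\infty$ with $\Lambda$ fixed. This proves the inequalities for $\mathrm{Lat}_\varepsilon(P)$. Steps 1 and 2 then give those for $\mathrm{Kac}(P)$, since $\varepsilon\le\varepsilon^{2/n}=\ell^{-2}$.

To obtain (1), let $\Lambda\to\infty$, divide by $h$, and let $h\downarrow0$. ∎

## 7. Proofs of the corollaries

**Corollary B.** Put $\sigma_x=\sqrt\beta\,s_x$. Then
$$V(y)=\frac{y^2}2-\log\big(1-q+q\cosh(\sqrt\beta\,y)\big)=\frac{1-\beta q}2\,y^2+\frac{\beta^2q(3q-1)}{24}\,y^4+O(y^6).$$
At $\beta=1/q$, the condition $V'>0$ reads $\sinh x<x(1-q+q\cosh x)$ for $x>0$. Comparing Taylor coefficients shows that it holds when $q\ge1/3$.

For $q>1/3$, varying $\beta$ gives a multicritical family with $n=2$ and $a_2=g/12$. For $P=g\varphi^4/12-t\varphi^2/2$ we have $W_1=-(g\mathfrak c+t)/2$. So $\mathrm{Kac}(P)$ has $\beta q=1+\ell^{-2}(g\mathfrak c+t)$. By (1), $m^*=0$ for bounded $t<t_c-2\delta$, and $m^*>0$ for bounded $t>t_c+2\delta$. Monotonicity in $\beta$ gives the first formula in (a).

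For the second formula, put $\omega=1-\ell^{-2}$ and write
$$\mathfrak c=\int_{[-\pi\ell,\pi\ell]^2}\frac{\omega^2\hat J(p/\ell)^2}{1-\omega\hat J(p/\ell)}\,\frac{dp}{4\pi^2}.$$
The function $\hat J(\cdot/\ell)$ converges to $\hat{\mathfrak K}$ locally uniformly, and in $L^2$ by Plancherel's identity. With (K), this gives convergence of the integral over $|p|>1$. On $|p|\le1$, the integrand differs from $(|p|^2+\ell^{-2})^{-1}$ by a uniformly bounded function. The latter expression contributes $\frac1{2\pi}\log\ell+o(1)$, and dominated convergence handles the difference.

At $(\beta,q)=(3,1/3)$, the coefficient of $y^6$ is $1/120$, and the map $(\beta,q)\mapsto(b_1,b_2)$ has nonzero Jacobian. This gives a multicritical family with $n=3$. For $P=\varphi^6/120+g\varphi^4/12-t\varphi^2/2$,
$$W_2=\frac g{12}-\frac{\mathfrak c}8,\qquad W_1=\frac{3\mathfrak c^2}8-\frac{g\mathfrak c+t}2 .$$
The relations $b_k=\ell^{2k-6}W_k$ are exactly those in (b). Apply (1). ∎

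**Corollary C.** Part (a) is immediate from (1).

For (b) we use the theorem of Panagiotis and Veitch [PaV], which extends [ABF]. It states that a nearest-neighbour ferromagnet on $\mathbb Z^2$, whose single-site measure is even and has super-Gaussian tails, has an exponentially decaying two-point function for all $\beta<\beta_c$. Here $\beta_c$ is the threshold for spontaneous magnetisation.

Absorb $t$ into $P$, so that $t_c(P)>0$. Fix $\varepsilon=1/k$, with $k\in\mathbb N$ so large that $6\delta<t_c(P)$. Dilating the lattice spins by $a=1+s\varepsilon^{10}$ replaces $U(u)$ by $U(au)-(a^2-1)u^2/(2\kappa)$. This is an admissible path of type (H).

By Proposition 5 and (1), the dilated version of $\mathrm{Lat}_\varepsilon(P-\delta\varphi^2)$ has
$$m^*\le e^{2\delta}m^*_{P-3\delta\varphi^2}=0 .$$
Dilation is equivalent to raising the inverse temperature. So $\mathrm{Lat}_\varepsilon(P-\delta\varphi^2)$ is strictly subcritical. By [PaV], its infinite-volume two-point function is at most $Ce^{-2\mu\varepsilon|x|}$ for some $\mu\in(0,1]$.

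The periodic measures of this model have uniformly bounded moments, by Lemma 2. They converge to its unique tempered Gibbs state [LP]. Take
$$w(x)=\exp\big(\mu\min(|x|,\,2R-|x|)\big).$$
By dominated convergence, $\limsup_{\Lambda\to\infty}\chi$ for the lattice model is bounded independently of $R$. Theorem A bounds $\chi_P$ by $e^{2\delta}$ times the lattice value. Since two-point functions are nonnegative, (b) follows. ∎
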